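\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}

\newenvironment{restated}[1]{\begin{trivlist}
\item[\hskip\labelsep{\bfseries Theorem #1}]}{\end{trivlist}}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\p{\mathbb{P}}
\def\Mbar{\overline{M}}
\def\XX{\mathcal{X}}
\def\UU{\mathcal{U}}
\def\Pen{\mathcal{P}}
\def\Eff{\overline{\mathrm{Eff}}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}

\title{The Birational Automorphisms of $M_{1,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
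The moduli space $M_{1,n}$ is rational for $n\le 10$ and is not uniruled for $n\ge 11$. The group law gives it a birational action of $PGL_{n-1}(\Z)$. We show that there are no other birational automorphisms when $n\ge 12$, but that $M_{1,11}$ has birational automorphisms which change the underlying curve. Then we embed $\Bir(M_{1,11})$ in $GL_{56}(\Z)$ as a subgroup of infinite index whose Zariski closure contains $SL_{56}$. We conclude that $M_{1,11}$ has a birational automorphism preserving no fibration. In addition, a minimal model of $M_{1,11}$ carries a pseudo-effective class at which the volume vanishes to a transcendental order.
\end{abstract}

\section{Introduction}\label{sec:intro}

A basic question about a moduli space is whether it remembers the objects it parameterizes. For stable curves the biregular form of this question is well understood. Apart from a few small cases, the only automorphisms of $\Mbar_{g,n}$ are the permutations of the marked points. This was proved by Bruno and Mella in genus 0 \cite{BM}, and by Massarenti in positive genus \cite{Mass}.

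Much less is known about the birational form of the question. One cannot expect a positive answer for a uniruled moduli space, since a rational one has a whole Cremona group of symmetries. For the remaining spaces the problem is to decide whether every birational automorphism preserves the underlying curve. In genus 1 the relevant range is known. Belorousski showed that $M_{1,n}$ is rational for $n\le10$ \cite{Bel}, \cite{CF}. Bini and Fontanari showed that its Kodaira dimension is 0 for $n=11$ and 1 for $n\ge12$ \cite{BF}.

Taking the last marked point as the origin, we may replace the other points by integral linear combinations of themselves. This gives a subgroup
$$PGL_{n-1}(\Z)\subset\Bir(M_{1,n}),$$
whose elements we call \emph{linear}. They leave the curve unchanged. Chen and Coskun used maps of this kind in their study of extremal divisors on $\Mbar_{1,n}$ \cite{CC}. We know of no earlier construction of a nonlinear automorphism for any $n\ge11$.

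In this paper we settle the problem in genus 1. The tools are Hassett's compactification with light marked points, pencils of plane cubics, and strong approximation for linear groups. For $n\ge12$ the answer is the expected one, and the proof is routine.

\begin{restated}{\ref{thm:large}}
For $n\ge12$, $\Bir(M_{1,n})=PGL_{n-1}(\Z)$.
\end{restated}

For $n=11$ the answer is negative.

\begin{restated}{\ref{thm:sigma}}
$M_{1,11}$ has a birational involution $\sigma$, defined over $\Q$, which does not preserve the $j$-invariant.
\end{restated}

A single such map is enough to make the group very large.

\begin{restated}{\ref{thm:dense}}
The action on the class group of a minimal model embeds $\Bir(M_{1,11})$ in $GL_{56}(\Z)$. The image has infinite index, and its Zariski closure contains $SL_{56}(\C)$.
\end{restated}

For comparison, the birational automorphisms of K3 surfaces, of hyperk\"ahler manifolds, and of the Calabi--Yau manifolds of Wehler type studied by Cantat and Oguiso \cite{CO} preserve a quadratic form on the N\'eron--Severi group. Here no nonconstant polynomial is preserved. Zariski dense discrete groups which are not lattices, yet contain a lattice of a smaller simple group of higher rank, were constructed by Danciger, Gu\'eritaud and Kassel using combination theorems \cite{DGK}. Theorem \ref{thm:dense} gives such a group as the full symmetry group of a moduli space.

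We draw two consequences. The first says that $M_{1,11}$ has no preferred fibration of any kind.

\begin{restated}{\ref{thm:primitive}}
There is $g\in\Bir(M_{1,11})$, defined over $\Q$, with the following properties.
\begin{itemize}
\item[(i)] For every $k\ge1$, the diagonal action of $g$ on $(M_{1,11})^k$ has a Zariski dense orbit.
\item[(ii)] $g$ preserves no subfield of $\C(M_{1,11})$ of transcendence degree strictly between $0$ and $11$.
\item[(iii)] The functions $j,\ j\circ g,\ \dots,\ j\circ g^{10}$ are algebraically independent.
\end{itemize}
\end{restated}

The second concerns the numerical dimension of a pseudo-effective class $D$, measured by the order of vanishing of $\vol(D+tA)$ for $A$ ample. For nef $D$ this order is an integer. Lesieutre found a class for which it is $3/2$ \cite{Les}, and Filip, Lesieutre and Tosatti found classes for which it oscillates between two values \cite{FLT}. We know of no earlier example in which it exists and is irrational.

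\begin{restated}{\ref{thm:volume}}
On a minimal model of $M_{1,11}$ there is a pseudo-effective real divisor class $D$ such that, for every ample class $A$,
$$\vol(D+tA)\asymp t^{\gamma}\qquad(t\to0^+),$$
where $\gamma$ is transcendental.
\end{restated}

These results leave a natural question open. We determine the Zariski closure of the identity component, but we do not find generators for $\Bir(M_{1,11})$. In particular we do not know whether $\sigma$ and the linear automorphisms generate it.

\subsection{Definition of the spaces $X_n$}

We work over $\C$, and we assume $n\ge11$ from now on.

\begin{defn}
Let $\XX_n$ be the stack of tuples $(C,p_1,\dots,p_n)$, where $C$ is a smooth genus 1 curve or a cycle of rational curves, the $p_i$ are smooth points of $C$ which are allowed to coincide, and every component of $C$ contains some $p_i$. Let $X_n$ be its coarse moduli space.
\end{defn}

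This is Hassett's space of weighted pointed curves with all weights equal to $\epsilon<1/n$. We use the following facts from \cite{Has}. The stack $\XX_n$ is a smooth proper Deligne--Mumford stack of dimension $n$, and $X_n$ is projective. There is a birational morphism $\Mbar_{1,n}\to X_n$. Its exceptional divisors are the divisors $\delta_{0,S}$ of curves with a rational tail marked by $S$, for $|S|\ge3$.

\subsection{Notation and conventions}

Put $r=n-1$. We write $\lambda$ for the Hodge class and $\Delta_{ik}$ for the divisor $p_i=p_k$. The $j$-invariant is a morphism $j:X_n\to\p^1$ with $j^*\mathcal{O}(1)=12\lambda$. Its fiber over a general elliptic curve $E$ is $E^r/\pm1$.

Let $\UU_n\subset\XX_n$ be the open substack of irreducible curves. Its complement has codimension 2. With $p_n$ as the origin, the smooth locus of an irreducible curve is a group, so $GL_r(\Z)$ acts biregularly on $\UU_n$. The kernel of the action on the coarse space is $\pm1$. This defines the linear subgroup
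$$L=PGL_r(\Z)\subset\Bir(X_n)=\Bir(M_{1,n}).$$

For a rational divisor class $D$, let $F(D)\subset\C(X_n)$ be the field generated by ratios of sections of the positive multiples of $D$. If $D'-D$ is $\Q$-effective, then $F(D)\subset F(D')$. Since $j$ has connected fibers, $F(\lambda)=\C(j)$. All subfields of $\C(X_n)$ are understood to contain $\C$.

\section{Class group}\label{sec:class}

\subsection{Canonical divisor and singularities}

Hassett's formula for the canonical class of $\XX_n$ is $13\lambda-2\Delta_{nodal}+\sum\psi_i$. Here $\Delta_{nodal}=12\lambda$ and $\psi_i=\lambda$. As in Cooper's computation of the canonical divisor of $X_n/S_n$ \cite{Coo}, this gives
\begin{equation}\label{eq:K}
K_{\XX_n}=(n-11)\lambda.
\end{equation}

\begin{lem}\label{lem:terminal}
The map $\XX_n\to X_n$ is an isomorphism in codimension 1, and $X_n$ has terminal $\Q$-factorial singularities.
\end{lem}

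\begin{proof}
Let $\phi$ be a nontrivial automorphism of $(C,p_1,\dots,p_n)$. If $C$ is smooth, then $\phi$ has a fixed point, so its order is at most 6.

Suppose $C$ is a cycle. Every component carries a marked point, so $\phi$ preserves every component. On a component where $\phi$ is nontrivial, it must exchange the two branches at the nodes, since otherwise it would fix three points of $\p^1$. If $C$ had three or more components, this would exchange two of them. So $C$ has at most two components, and $\phi$ is an involution acting nontrivially on each.

In both cases $\phi$ acts nontrivially on every line $T_{p_i}C$, and $h^0(T_C)\le2$. The tangent space of $\XX_n$ contains
$$\Big(\bigoplus_i T_{p_i}C\Big)\Big/H^0(T_C).$$
Hence $\phi$ has at least $n-2\ge9$ eigenvalues different from 1 on the tangent space. It is not a reflection, and its age is at least $9/6>1$. The Reid--Tai criterion \cite{Reid} says that a quotient singularity without reflections is terminal when all nontrivial elements have age greater than 1. Quotient singularities are $\Q$-factorial.
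\end{proof}

By (\ref{eq:K}), $X_n$ is therefore a minimal model. A birational map between projective terminal varieties with nef canonical class is an isomorphism in codimension 1 \cite[Section 3.8]{KM}. We obtain:

\begin{cor}\label{cor:small}
Every $g\in\Bir(X_n)$ is an isomorphism in codimension 1. Strict transform defines an action of $\Bir(X_n)$ on $N:=\Cl(X_n)$. It preserves effective classes and their volumes, and $g^*F(gD)=F(D)$.
\end{cor}

\subsection{Construction of coordinates}

The Picard group of the stack $\overline{\mathcal{M}}_{1,n}$ is freely generated by $\lambda$ and the classes $\delta_{0,S}$ with $|S|\ge2$. See \cite{AC} for rational coefficients and \cite{FV} for integer coefficients. It follows that $N$ is free, with basis $\lambda$ and the $\Delta_{ik}$. For $n=11$ its rank is $1+55=56$.

Let $z_1,\dots,z_r$ be the coordinates on $\Z^r$, and set $z_n=0$. Let $\mathcal{Q}$ be the space of rational quadratic forms in $z_1,\dots,z_r$.

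\begin{defn}
For a primitive integral linear form $\ell=\sum a_iz_i$, let $D_\ell$ be the closure of the divisor in $\UU_n$ on which $\sum a_ip_i=0$ in the group law.
\end{defn}

Thus $\Delta_{ik}=D_{z_i-z_k}$, and $L$ permutes the $D_\ell$ transitively. We define two linear maps on $N$.

For the first, fix an elliptic curve $E$ without complex multiplication. Identify $NS(E^r)_\Q$ with $\mathcal{Q}$ in the usual way, so that the kernel of $\ell$ has class $\ell^2$. Effective classes are positive semidefinite, and the ample classes are the positive definite ones. Restriction to $E^r$ gives a map $\rho:N_\Q\to\mathcal{Q}$.

For the second, take a general pencil of plane cubics and put all the marked points at one base point. This is a complete curve in $\UU_n$, fixed pointwise by $L$. Let $w:N\to\Z$ be the degree on this curve. Then $w(\lambda)=1$, and $w(\Delta_{ik})=-1$ because the base point gives a section of self-intersection $-1$. This is Cooper's test curve $\gamma_t$, and these numbers are computed in \cite[Section 4]{Coo}. Since $w$ is $L$-invariant, we have the following table.
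\begin{equation}\label{table}
\begin{array}{|c|c|c|}\hline
 & \rho & w\\ \hline
\lambda & 0 & 1\\ \hline
D_\ell & \ell^2 & -1\\ \hline
\end{array}
\end{equation}

The forms $(z_i-z_k)^2$ for $1\le i<k\le n$ are a basis of $\mathcal{Q}$. We deduce:

\begin{lem}\label{lem:split}
Let $W=\ker w\subset N_\Q$. Then $N_\Q=\Q\lambda\oplus W$ as a representation of $L$, and $\rho$ maps $W$ isomorphically onto $\mathcal{Q}$. The class in $W$ corresponding to $\ell^2$ is $D_\ell+\lambda$.
\end{lem}

\section{Automorphisms preserving the $j$-fibration}\label{sec:linear}

\begin{prop}\label{prop:linear}
An element $g\in\Bir(X_n)$ is linear if and only if $\rho(g\lambda)=0$.
\end{prop}

\begin{proof}
Linear automorphisms fix $\lambda$. Conversely, suppose $\rho(g\lambda)=0$. Then $g\lambda$ is a multiple of $\lambda$, and the multiple is positive since $12\lambda$ is effective. So $g$ preserves $F(\lambda)=\C(j)$. For very general $E$, it therefore induces a birational map
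$$E^r/\pm1\dashrightarrow E'^{\,r}/\pm1$$
onto another fiber of $j$.

Since $r\ge3$, both fibers are terminal with $2K\sim0$, so this map is an isomorphism in codimension 1. The fundamental group of the smooth locus of either fiber is $\Z^{2r}\rtimes\{\pm1\}$, and it is unchanged by removing a subset of codimension 2. Its subgroup $\Z^{2r}$ consists of the identity and the elements of infinite order. Hence the map lifts to a birational map $E^r\dashrightarrow E'^{\,r}$ commuting with $-1$. A birational map of abelian varieties is a group isomorphism followed by a translation. Here the translation is by a 2-torsion point.

As $E$ has no complex multiplication, $\Hom(E,E')$ is generated by one isogeny $\phi$. The group isomorphism is $\phi\otimes M$ for an integer matrix $M$, and its degree is $(\deg\phi)^r(\det M)^2$. So $E'\simeq E$ and $M\in GL_r(\Z)$. In particular $j\circ g=j$.

Some matrix $M$ occurs for uncountably many $E$. After composing $g$ with $M^{-1}$, we have $[2]\circ g=[2]$ on uncountably many fibers, and hence on $X_n$. On the geometric generic fiber of $j$, the map $[2]$ is a Galois cover with group $E[2]^r$. So $g$ is the translation by a point of $E[2]^r$ fixed by the Galois group of $\C(j)$. That group permutes the three nonzero points of $E[2]$ transitively, so $g$ is the identity.
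\end{proof}

\begin{thm}\label{thm:large}
For $n\ge12$, $\Bir(M_{1,n})=PGL_{n-1}(\Z)$.
\end{thm}

\begin{proof}
By Corollary \ref{cor:small}, every birational automorphism fixes the canonical class. By (\ref{eq:K}) it fixes $\lambda$, and Proposition \ref{prop:linear} applies.
\end{proof}

For the rest of the paper $n=11$ and $X=X_{11}$.

\section{A nonlinear involution of $M_{1,11}$}\label{sec:sigma}

We fiber $X$ by elliptic curves along which $j$ varies. Each of them is a fiber product of two double covers of the base of a pencil of cubics. Base changes of this kind go back to N\'eron's construction of elliptic curves of large rank \cite{Ner}; see also \cite{Sal}. The point here is that exactly one of our curves passes through a general point of $X$, and that it comes with an origin.

\subsection{A plane model}

\begin{defn}
Let $Z$ be the variety of tuples $(C,p_1,\dots,p_{10})$, where $C\subset\p^2$ is a smooth cubic, the $p_i$ are distinct points of $C$, and $p_1,\dots,p_4$ is the standard projective frame.
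\end{defn}

$Z$ is irreducible of dimension $5+6=11$.

\begin{lem}\label{lem:plane}
$Z$ is birational to $M_{1,11}$.
\end{lem}

\begin{proof}
Given a general point of $Z$, let $p_{11}$ be the third point of $C$ on the line $\overline{p_7p_8}$. Conversely, embed a general 11-pointed curve in $\p^2$ by $|p_7+p_8+p_{11}|$. A unique choice of coordinates makes $p_1,\dots,p_4$ the standard frame. These constructions are inverse to each other.
\end{proof}

\subsection{Construction of the elliptic fibration}

Fix a general point $t=(p_5,p_6,p_7,p_8,b)$ of $(\p^2)^5$. The cubics through $p_1,\dots,p_8$ form a pencil $\Pen\simeq\p^1$. It has nine distinct base points, all its members are integral, and its $j$-map $J:\Pen\to\p^1$ is nonconstant.

For $i=1,2$, let $B_i$ be the line through $p_i$ and $b$. A general choice of $b$ amounts to a general and independent choice of these two lines. The only base point on $B_i$ is $p_i$, and the general member of $\Pen$ is transverse to $B_i$ there. After removing $p_i$, the pencil therefore cuts out a morphism of degree two,
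$$f_i:B_i\to\Pen.$$
Both $f_1$ and $f_2$ send $b$ to the member $C_b$ of $\Pen$ passing through $b$.

\begin{lem}\label{lem:general}
For general $t$,
\begin{itemize}
\item[(i)] $f_1$ and $f_2$ have no common branch point,
\item[(ii)] $f_1$ and $f_2$ are unramified at $b$, and $J$ is unramified at $C_b$.
\end{itemize}
\end{lem}

\begin{proof}
The conditions are open, so we may check them one at a time. Fix $\Pen$ and $B_1$, and let $C',C''$ be the branch points of $f_1$. They are integral cubics which are smooth at $p_2$. A general line through $p_2$ meets each of them in two further distinct points, which proves (i). As $B_2$ varies, $b$ sweeps out $B_1$. So for general $B_2$, the nonconstant map $J\circ f_1$ is unramified at $b$. The statement for $f_2$ follows by symmetry.
\end{proof}

\begin{defn}
Let $\Gamma_t=B_1\times_{\Pen}B_2$, and let $o=(b,b)\in\Gamma_t$.
\end{defn}

By (i), $\Gamma_t$ is a double cover of $B_1$ branched at four distinct points. So $(\Gamma_t,o)$ is an elliptic curve. Let $Y$ be the total space of this family over a dense open subset of $(\p^2)^5$. It is irreducible of dimension 11.

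\begin{lem}\label{lem:fibration}
The rational map
$$Y\dashrightarrow Z,\qquad (t,x,y)\mapsto(f_1(x),p_1,\dots,p_8,x,y)$$
is birational.
\end{lem}

\begin{proof}
For a general point $(x,y)$ of $\Gamma_t$, the cubic $f_1(x)=f_2(y)$ is smooth and the ten points are distinct, so the map is defined. It is generically injective, because $b$ is recovered as $\overline{p_1x}\cap\overline{p_2y}$. Both varieties are irreducible of dimension 11.
\end{proof}

\begin{thm}\label{thm:sigma}
$M_{1,11}$ has a birational involution $\sigma$, defined over $\Q$, which does not preserve the $j$-invariant.
\end{thm}

\begin{proof}
Let $\sigma$ be negation on the elliptic curves $(\Gamma_t,o)$, transported to $M_{1,11}$ by Lemmas \ref{lem:plane} and \ref{lem:fibration}. All the constructions are defined over $\Q$.

The restriction of $j$ to $\Gamma_t$ is the composite of $\Gamma_t\to\Pen$ with $J$. By Lemma \ref{lem:general}(ii), its differential at $o$ is nonzero. But $\sigma$ fixes $o$ and acts on $T_o\Gamma_t$ by $-1$. Hence $j\circ\sigma\ne j$.
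\end{proof}

\section{Zariski closure}\label{sec:dense}

Let $G\subset\Bir(X)$ be the subgroup generated by $L$ and $\sigma$. It is finitely generated, and its elements are defined over $\Q$.

\begin{lem}\label{lem:index}
$L$ has infinite index in $G$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:sigma} and Proposition \ref{prop:linear}, $\rho(\sigma\lambda)\ne0$. A nonzero quadratic form has an infinite orbit under $SL_{10}(\Z)$. So the orbit $G\lambda$ is infinite, while $L$ fixes $\lambda$.
\end{proof}

\begin{lem}\label{lem:weight}
If $g\in\Bir(X)$ and $w(g\lambda)>0$, then $g$ is linear.
\end{lem}

\begin{proof}
Suppose $g$ is not linear, and put $D=g\lambda$. The form $\rho(D)$ is nonzero by Proposition \ref{prop:linear}, and it is positive semidefinite because $12D$ is effective. Diagonalizing over $\Q$, write it as a nonempty sum $\sum c_a\ell_a^2$, with $c_a>0$ and $\ell_a$ primitive. By Lemma \ref{lem:split},
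$$D=w(D)\lambda+\sum_a c_a(D_{\ell_a}+\lambda).$$
So $F(D)$ contains both $F(\lambda)=\C(j)$ and $F(D_{\ell_1}+\lambda)$.

The Weierstrass function $\wp$, evaluated at the point $\ell_1(p_1,\dots,p_{10})$, is a section of $2(D_{\ell_1}+\lambda)$. Hence $F(D_{\ell_1}+\lambda)$ contains $\wp^2/E_4$, where $E_4$ is the Eisenstein series of weight 4. This function is not constant on the fibers of $j$. Thus $F(D)$ has transcendence degree at least 2. This contradicts $g^*F(D)=F(\lambda)$.
\end{proof}

\begin{prop}\label{prop:dense}
The Zariski closure $\mathbf{G}$ of the image of $G$ in $GL(N_\C)$ contains $SL(N_\C)$.
\end{prop}

\begin{proof}
Since $SL_{10}(\Z)$ is Zariski dense in $SL_{10}(\C)$, Lemma \ref{lem:split} shows that $\mathbf{G}$ contains the image of $SL_{10}(\C)$ acting on $\C\lambda\oplus W_\C$. Write
$$\mathfrak{gl}(N_\C)=\mathfrak{u}^-\oplus\mathfrak{l}\oplus\mathfrak{u}^+,$$
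where $\mathfrak{l}$ is the block diagonal part, $\mathfrak{u}^+=\Hom(\C\lambda,W_\C)$ and $\mathfrak{u}^-=\Hom(W_\C,\C\lambda)$.

A generator of the center of $SL_{10}(\C)$ acts on $W_\C$ by a primitive fifth root of unity. So it has distinct eigenvalues on the three summands, and the Lie algebra $\mathfrak{g}$ of $\mathbf{G}$ is the sum of its intersections with them. Each of $\mathfrak{u}^\pm$ is an irreducible representation of $SL_{10}(\C)$. Hence it either lies in $\mathfrak{g}$ or meets $\mathfrak{g}$ trivially.

Let $G^0\subset G$ be the preimage of the identity component of $\mathbf{G}$. It has finite index.

If $\mathfrak{g}\cap\mathfrak{u}^+=0$, then $G^0$ preserves the line $\C\lambda$. So $G^0\subset L$ by Proposition \ref{prop:linear}, contrary to Lemma \ref{lem:index}.

If $\mathfrak{g}\cap\mathfrak{u}^-=0$, then $G^0$ preserves $W$, and it acts on $N/(N\cap W)\simeq\Z$ by signs. So a subgroup of index at most 2 in $G^0$ preserves $w$. By Lemma \ref{lem:weight} this subgroup lies in $L$, again contrary to Lemma \ref{lem:index}.

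Thus $\mathfrak{g}$ contains $\mathfrak{u}^+$ and $\mathfrak{u}^-$. In a suitable basis they are spanned by the elementary matrices $e_{i0}$ and $e_{0i}$ for $1\le i\le55$, and these generate $\mathfrak{sl}_{56}$.
\end{proof}

\begin{thm}\label{thm:dense}
The action on $N$ embeds $\Bir(M_{1,11})$ in $GL_{56}(\Z)$. The image has infinite index, and its Zariski closure contains $SL_{56}(\C)$.
\end{thm}

\begin{proof}
An element acting trivially on $N$ is linear by Proposition \ref{prop:linear}. Its matrix fixes every quadratic form, so it is $\pm1$. This proves injectivity.

A subgroup of finite index in $GL(N)$ contains a power of every transvection. In particular it contains an element sending $\lambda$ to $\lambda-m\Delta_{12}$ for some $m>0$. The image of this class under $\rho$ is not positive semidefinite, so no such element lies in $\Bir(X)$.

The last assertion is Proposition \ref{prop:dense}.
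\end{proof}

\section{Invariant fibrations}\label{sec:dynamics}

\subsection{Generic elements}

\begin{defn}
An element $g\in G$ is \emph{generic} if its characteristic polynomial on $N$ is irreducible over $\Q$, with Galois group acting 2-transitively on the roots.
\end{defn}

We use the strong approximation theorem in the following form.

\begin{thm}[\cite{MVW}]\label{thm:MVW}
A finitely generated Zariski dense subgroup of $SL_d(\Z)$ surjects onto $SL_d(\Z/m)$ for every $m$ prime to some fixed integer.
\end{thm}

\begin{lem}\label{lem:generic}
There are an integer $m$ and a class $c\in SL(N/mN)$ such that the set $G_c$ of elements of $G\cap SL(N)$ congruent to $c$ is Zariski dense in $SL(N_\C)$, and every element of $G$ congruent to $c$ is generic.
\end{lem}

\begin{proof}
A generator of the norm one subgroup of $\F_{p^d}^*$ gives an element of $SL_d(\F_p)$ with irreducible characteristic polynomial. Take $m=pq$ for two large primes $p\neq q$. Choose $c$ so that its characteristic polynomial is irreducible modulo $p$, and has irreducible factors of degrees 1 and 55 modulo $q$. For any integer matrix congruent to $c$, the characteristic polynomial is irreducible and its Galois group contains a 55-cycle. So this group is 2-transitive.

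By Proposition \ref{prop:dense} and Theorem \ref{thm:MVW}, $G_c$ is nonempty. It is a coset of a subgroup of finite index in $G\cap SL(N)$. Since $SL(N_\C)$ is connected, it is Zariski dense.
\end{proof}

\subsection{Primitivity}

That irreducibility on the N\'eron--Severi group should force primitivity is an idea of Oguiso \cite{Og}. Invariant fibrations with fibers of general type were studied by Lo Bianco \cite{LB}. We give a complete argument in our situation.

\begin{lem}\label{lem:functions}
If $g$ is generic, then every rational function on $X^k$ invariant under the diagonal action of $g$ is constant.
\end{lem}

\begin{proof}
Since $N$ is finitely generated, a resolution of $X$ has irregularity zero. Hence $\Cl(X^k)=N^{\oplus k}$. The polar divisor of an invariant function has an invariant class. As 1 is not an eigenvalue of $g$, this class is zero. An effective divisor of class zero on a normal projective variety is zero.
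\end{proof}

\begin{prop}\label{prop:primitive}
A generic element $g$ preserves no subfield of $\C(X)$ of transcendence degree strictly between $0$ and $11$.
\end{prop}

\begin{proof}
Suppose $g$ preserves such a field $F$. We may replace $F$ by its algebraic closure in $\C(X)$. Choose a projective resolution $\widetilde X\to X$ with a morphism $\pi:\widetilde X\to S$ onto a projective model of $F$. A general fiber $\Phi$ of $\pi$ is smooth, connected and of positive dimension.

Call a prime divisor \emph{vertical} if its valuation is nontrivial on $F$. The vertical prime divisors of $X$ span a $g$-invariant subspace of $N_\Q$. It is nonzero, since it contains the polar divisor of any nonconstant element of $F$. By irreducibility it is all of $N_\Q$. Therefore an ample divisor $H$ on $\widetilde X$ is $\Q$-linearly equivalent to a combination of vertical divisors and exceptional divisors.

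Since $X$ is terminal and $K_X\sim0$, the class $K_{\widetilde X}$ is a combination of all the exceptional divisors with positive coefficients. Restricting to $\Phi$, we see that $aK_\Phi-H|_\Phi$ is $\Q$-effective for large $a$. So $\Phi$ is of general type, and $\Bir(\Phi)$ is finite.

Choose $e$ so that $|eK_\Phi|$ maps the general fiber birationally onto its image in $\p^M$. Consider the pairs $(\varphi(\Phi),\varphi(x))$, where $x\in\widetilde X$ is general, $\Phi$ is the fiber through $x$, and $\varphi$ is given by any basis of $H^0(eK_\Phi)$. Their closure in $\mathrm{Chow}(\p^M)\times\p^M$ is an irreducible variety $P$ with an action of $PGL_{M+1}$.

There is no dense orbit in $P$, for otherwise two general points of $\Phi$ would differ by an element of $\Bir(\Phi)$. By Rosenlicht's theorem that rational invariants separate general orbits \cite{Ros}, $P$ has a nonconstant invariant rational function. This defines a nonconstant rational function on $X$. It is $g$-invariant, because $g$ maps general fibers birationally onto general fibers. This contradicts Lemma \ref{lem:functions}.
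\end{proof}

\begin{thm}\label{thm:primitive}
Let $g\in G$ be generic. Then
\begin{itemize}
\item[(i)] for every $k\ge1$, the diagonal action of $g$ on $(M_{1,11})^k$ has a Zariski dense orbit,
\item[(ii)] $g$ preserves no subfield of $\C(M_{1,11})$ of transcendence degree strictly between $0$ and $11$,
\item[(iii)] the functions $j,\ j\circ g,\ \dots,\ j\circ g^{10}$ are algebraically independent.
\end{itemize}
\end{thm}

\begin{proof}
Amerik and Campana proved that a dominant rational self-map of a complex projective variety has a Zariski dense orbit unless it preserves a nonconstant rational function \cite{AmC}. So (i) follows from Lemma \ref{lem:functions}. Part (ii) is Proposition \ref{prop:primitive}.

For (iii), let $k\ge1$ be the least integer such that $j\circ g^k$ is algebraic over $\C(j,\dots,j\circ g^{k-1})$. Let $F$ be the algebraic closure of this field in $\C(X)$. Then $g^*F\subset F$. Both fields are algebraically closed in $\C(X)$ and have transcendence degree $k$, so they are equal. By (ii), $k=11$.
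\end{proof}

\section{Effective cone}\label{sec:cone}

Let $\Eff\subset N_\R$ be the closure of the cone of effective classes. Its interior is the big cone. The volume is a continuous function on $N_\R$ which is homogeneous of degree 11 and positive exactly on the big cone \cite[Section 2.2]{Laz}. Both $\Eff$ and the volume are invariant under $\Bir(X)$.

Call a linear map \emph{proximal} if it has a unique eigenvalue of largest absolute value, and this eigenvalue is simple. The corresponding eigenline is the \emph{attracting line}. Proximality is an open condition, and the attracting line varies continuously. If $g\in\Bir(X)$ is proximal on $N_\R$, iterating a general ample class shows that its largest eigenvalue is positive, and that its attracting line is spanned by a class in $\Eff$.

\subsection{Construction of the eigenclasses}

\begin{lem}\label{lem:eigen}
There is a generic $g\in G$ such that $g$ and $g^{-1}$ are proximal, with attracting lines spanned by classes $D_+,D_-\in\Eff$ whose sum is big.
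\end{lem}

\begin{proof}
Write $s:\mathcal{Q}_\R\to W_\R$ for the inverse of $\rho|_W$. By Lemma \ref{lem:split} and continuity, $s(\ell^2)\in\Eff$ for every real linear form $\ell$. Put
$$x=s(z_1^2)=D_{z_1}+\lambda.$$
By Lemma \ref{lem:generic} we may choose $a\in G_c$ such that $\rho(ax)$ and $\rho(a^{-1}x)$ are both nondegenerate. These classes are pseudo-effective, so the two forms are positive definite.

We first check that $x+a^{-1}x$ is big. The class $y=a^{-1}x$ is ample on the general fiber of $j$, so $y+M\lambda$ is big for some $M>1$. Hence
$$y+\lambda=\tfrac1M(y+M\lambda)+\big(1-\tfrac1M\big)y$$
is big, and so is $x+y=D_{z_1}+(y+\lambda)$.

Next take $h\in SL_{10}(\Z)$ whose action on linear forms has distinct positive eigenvalues, for example a totally positive matrix. Let $\ell_+$ and $\ell_-$ be eigenvectors for the largest and smallest eigenvalues. Neither is proportional to a rational form, since these eigenvalues are not 1. So there is $v\in\Z^{10}$ with $z_1(v)=0$ and $\ell_\pm(v)\neq0$. Conjugating $h$ by a high power of the transvection $\ell\mapsto\ell+\ell(v)z_1$, and rescaling $\ell_\pm$, we may assume that both $\ell_\pm$ are as close to $z_1$ as we like. Then $x_\pm=s(\ell_\pm^2)$ are close to $x$, and we may assume that
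\begin{equation}\label{eq:open}
x_++a^{-1}x_-\ \text{is big},\qquad \rho(ax_+)\ \text{and}\ \rho(a^{-1}x_-)\ \text{are positive definite}.
\end{equation}

By Lemma \ref{lem:split}, $h^{\pm1}$ is proximal on $N_\R$ with attracting line $\R x_\pm$. The projection onto this line along the other eigenspaces is
$$u\mapsto\rho(u)(e_\pm)\,x_\pm,$$
where $e_\pm\in\R^{10}$ is the member of the dual eigenbasis corresponding to $\ell_\pm$.

Put $g_k=h^ka$. As $k\to\infty$, suitable positive multiples of $g_k$ and of $g_k^{-1}$ converge to the rank one operators
$$u\mapsto\rho(au)(e_+)\,x_+\qquad\text{and}\qquad u\mapsto\rho(u)(e_-)\,a^{-1}x_-.$$
By (\ref{eq:open}) both operators have positive trace, so they are proximal. Hence for large $k$ the maps $g_k^{\pm1}$ are proximal, with attracting lines spanned by classes $D_+$ close to $x_+$ and $D_-$ close to $a^{-1}x_-$. The forms $\rho(-D_\pm)$ are not positive semidefinite, so it is $D_\pm$ rather than $-D_\pm$ that lies in $\Eff$. The sum $D_++D_-$ is big by (\ref{eq:open}).

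Finally, take $k$ divisible by the order of $h$ on $N/mN$. Then $g_k$ is congruent to $c$, so it is generic.
\end{proof}

\subsection{Computation of the volume}

The estimate in the next proof is Lesieutre's \cite{Les}. In his example an automorphism and its inverse have the same spectral radius, which makes the exponent rational. Zariski density lets us make the two spectral radii multiplicatively independent.

\begin{thm}\label{thm:volume}
There are a class $D\in\Eff$ and a transcendental number $\gamma$ such that, for every ample class $A$ on $X$, the ratio $\vol(D+tA)/t^\gamma$ is bounded between positive constants as $t\to0^+$.
\end{thm}

\begin{proof}
Take $g$ and $D_\pm$ as in Lemma \ref{lem:eigen}, and let $D=D_+$. Write
$$gD_+=\alpha D_+,\qquad g^{-1}D_-=\beta D_-.$$
Then $\alpha,\beta>1$, because $\det g=\pm1$. As $k\to\infty$, we have $\beta^{-k}g^{-k}A\to\kappa D_-$ for some real $\kappa$. Since $A-\epsilon D_-\in\Eff$ for small $\epsilon>0$, and $-D_-\notin\Eff$, we have $\kappa>0$.

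Given a small $t>0$, choose $k$ so that $u=t(\alpha\beta)^k$ lies in $[1,\alpha\beta]$. Then
$$\alpha^kg^{-k}(D_++tA)=D_++u\,\beta^{-k}g^{-k}A.$$
Every combination of $D_+$ and $D_-$ with positive coefficients is big. So as $t\to0$, the right side stays in a compact subset of the big cone. Taking volumes,
$$\vol(D+tA)\asymp\alpha^{-11k}\asymp t^\gamma,\qquad \gamma=\frac{11\log\alpha}{\log\alpha+\log\beta}.$$

It remains to show that $\log\alpha/\log\beta$ is transcendental. By the Gelfond--Schneider theorem, it suffices to show that it is irrational. Suppose $\alpha^p=\beta^q$ for positive integers $p,q$. The eigenvalues $\mu_1=\alpha$ and $\mu_2=\beta^{-1}$ of $g$ then satisfy $\mu_1^p\mu_2^q=1$. Let $\mu_3$ be a third eigenvalue. Since the Galois group is 2-transitive,
$$\mu_1^p\mu_3^q=1=\mu_2^p\mu_3^q.$$
This gives $|\mu_1|=|\mu_2|$, whereas $\mu_1>1>\mu_2>0$.
\end{proof}

\end{document}
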